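\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\allowdisplaybreaks
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\les{\lesssim}
\def\la{\lambda}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title[Talbot effect to all orders]{Talbot effect to all orders and the integrability of the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the periodic nonlinear Schr\"odinger equation (NLS) with piecewise smooth data at rational times. It is known that the jumps of the data reappear at these times, up to a continuous error. We prove that for the cubic NLS, focusing or defocusing, this revival holds to all orders. If the breaks of the data are at rational points, then the solution is again piecewise smooth, and for step functions it is piecewise real analytic. We also prove that no other polynomial NLS has this property: at the revival time, almost every small step function evolves into a function which is smooth on no interval.
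\end{abstract}

\maketitle

\section{Introduction}

The self-imaging of a periodic grating, discovered by Talbot \cite{talbot}, is modelled by the linear Schr\"odinger equation on $\T=\R/2\pi\Z$, see Berry and Klein \cite{berklei}. When $\frac t{2\pi}$ is rational the propagator is a finite combination of translations \cite{berklei,mtay,olv}, so a piecewise smooth function evolves into a piecewise smooth function. At irrational times data of bounded variation become continuous, and typically fractal, as shown by Oskolkov \cite{osk} and Rodnianski \cite{rod}.

Chen and Olver \cite{chenolv,chenolv1} found numerically that the dichotomy survives for nonlinear equations, integrable or not. Erdo\u gan and Tzirakis \cite{ET} proved this for the cubic NLS, by showing that for data of bounded variation the solution differs from a linear solution by a function in $H^{1-}$. Nonlinear smoothing has since been the standard approach, see \cite{CET,KST,McC}. The recent papers of Chen \cite{Chen} and of Boulton and Pelloni \cite{BP} use it to describe the jumps and cusps of Benjamin--Ono solutions, again modulo a continuous function. For related phenomena with Dirac masses as data, see \cite{HV,BV}.

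Smoothing estimates gain a fixed amount of regularity, and they make no distinction between rational and irrational times. They locate the jumps, but they do not decide whether the profile between the jumps is smooth, as it is in the linear case, or a milder fractal. In this paper we answer this question for
\be\label{nls}
iu_t+u_{xx}+f(|u|^2)u=0,\qquad u(x,0)=g(x),\qquad x\in\T,
\ee
where $f$ is a real polynomial. The answer depends on whether the equation is integrable.

Let $S\subset\T$ be finite. A function is \emph{piecewise $C^k$ (smooth, analytic) with breaks in $S$} if its restriction to each arc of $\T\setminus S$ extends to a $C^k$ ($C^\infty$, real analytic) function on the closed arc. We write $\Lambda_Q=\frac{2\pi}Q\Z$. Our main result is the following.

\begin{theorem}\label{main}
Let $f(\rho)=\mu\rho$ with $\mu\in\R\setminus\{0\}$, and let $t=2\pi p/q$. Assume that $g$ is piecewise smooth with breaks in $S$, and let $G$ be the subgroup of $\T$ generated by $S$ and $2\pi/q$. Then\\
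i) For every $k$ the function $u(\cdot,t)$ is piecewise $C^k$, with breaks in a finite subset of $G$.\\
ii) If $S\subset\Lambda_Q$ and $q\mid Q$, then $u(\cdot,t)$ is piecewise smooth with breaks in $\Lambda_Q$.\\
iii) If in ii) $g$ is a step function, then $u(\cdot,t)$ is piecewise analytic with breaks in $\Lambda_Q$.
\end{theorem}

The data may be of any size. For instance, the solution with $g=\chi_{[0,\pi]}$ consists of finitely many analytic arcs at every rational time. Our second result is a converse.

\begin{theorem}\label{converse}
Let $\deg f\geq2$, $Q\geq3$, and $t\in2\pi\Z\setminus\{0\}$. Let $V_Q\cong\C^Q$ be the space of step functions with breaks in $\Lambda_Q$. Then for almost every $g$ in a neighborhood of $0$ in $V_Q$, the function $u(\cdot,t)$ is not $C^\infty$ on any open interval.
\end{theorem}

To prove Theorem~\ref{main} we show that at a rational time the cubic NLS flow coincides with the time one map of an ordinary differential equation in $L^2$, which contains no derivatives. Its vector field is a sum of integrals over polytopes, and the singularities of these integrals come only from the vertices. Theorem~\ref{converse} follows from the arithmetic of the six wave resonances.

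\section{Discussion of earlier results and the proof of Theorem~\ref{main}}\label{sec:discuss}

Until Section~\ref{sec:conv} we take $f(\rho)=\mu\rho$ and $t=2\pi p/q$. By Bourgain's theorem \cite{bourgain} the equation is globally wellposed in $L^2$, the solution depends continuously on the data, and smooth data give smooth solutions. We put
$$P=\mu\|g\|_2^2/\pi,\qquad w=-\tfrac\mu2\,\overline v,$$
where $v$ is the function under consideration.

Let $m$ be odd. For $x\leq y_1\leq\dots\leq y_m\leq x+2\pi$ set
\be\label{theta}
\theta=y_1-y_2+y_3-\dots+y_m-x\in[0,2\pi].
\ee
Define $B_1(f_1)(x,\theta)=f_1(x+\theta)$, and for $m\geq3$
$$B_m(f_1,\dots,f_m)(x,\theta)=\int f_1(y_1)\cdots f_m(y_m)\,dy_2\cdots dy_m,$$
where the integral is over the ordered points satisfying \eqref{theta}. For $m\geq3$ and any $l$ we have
\be\label{Bm}
|B_m|\leq\frac{C^m}{\sqrt{m!}}\prod_i\|f_i\|_2,\qquad
|B_m|\leq\frac{C^m}{m!}\|f_l\|_1\prod_{i\neq l}\|f_i\|_\infty.
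\ee
For the first bound, apply Cauchy--Schwarz in $y_2$ to $f_1f_2$, and then on the simplex of the remaining variables. For the second, use \eqref{theta} to eliminate a variable other than $y_l$. Let
$$B(v)=\sum_{m\text{ odd}}B_m(v,w,v,\dots,w,v).$$

Let $r(n)\in[0,2\pi)$ be the residue of $tn^2$ modulo $2\pi$. It is $q$-periodic, so $r(n)=\sum_{j=0}^{q-1}\rho_je^{2\pi ijn/q}$. Given a function $\kappa$ on $(0,2\pi)$, define
\be\label{X}
X(v)(x)=-i\sum_{j=0}^{q-1}\rho_jB(v)\big(x,\tfrac{2\pi j}q\big)+\int_0^{2\pi}\kappa(\theta)B(v)(x,\theta)\,d\theta .
\ee
We write $X=L+R$, where $Lv=-i\sum_j\rho_jv(\cdot+\frac{2\pi j}q)$. The multiplier of $L$ is $-ir(n)$. Hence each $e^{sL}$ is a combination of translations by elements of $\Lambda_q$, and $e^L=e^{it\partial_{xx}}$. By \eqref{Bm},
\begin{align}
\|R(v)-R(v')\|_\infty&\les\|v-v'\|_2&&\text{on bounded subsets of }L^2,\label{R2}\\
\|R(v)-R(v')\|_\infty&\les\|v-v'\|_1&&\text{on bounded subsets of }L^\infty,\label{R1}
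\end{align}
with constants depending on $\|\kappa\|_2$ and $\|\kappa\|_\infty$ respectively.

\begin{theorem}\label{ode}
For every $g\in L^2(\T)$ there is a $\kappa\in L^\infty(0,2\pi)$ such that
\be\label{flow}
\partial_sv=X(v),\qquad v(0)=g,
\ee
has a solution in $C^1([0,1];L^2)$, and $u(\cdot,t)=e^{iPt}v(1)$.

If $g$ is as in Theorem~\ref{main}, then for every $k$ the function $\kappa$ is piecewise $C^k$ with breaks in a finite subset of $G$. If $g$ is a step function as in part iii), then $\kappa$ has breaks in $\Lambda_Q$ and its pieces extend to entire functions.
\end{theorem}

The idea is that the action variables $I_n$ generate $2\pi$-periodic flows, so that the part $t\sum n^2I_n$ of the Hamiltonian can be replaced by $\sum r(n)I_n$. Several ingredients are known. For the actions as contour integrals see \cite{GK}, and \cite{KT} in the focusing case. The Hamiltonian minus its linear part in the actions was studied in \cite{Kor}, and for KdV in \cite{KMMT}. Lemma~\ref{lem:flows} below is a form of the classical factorization method, see \cite{FT}. Approximation by flows which preserve the spectrum is in the spirit of Killip and Vi\c san \cite{KV}. We do not use Birkhoff coordinates, which is why both signs of $\mu$ can be treated together.

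Duhamel's formula for \eqref{flow} reads
\be\label{duh}
v(s)=e^{sL}g+\int_0^se^{(s-s')L}R(v(s'))\,ds'.
\ee

\begin{corollary}\label{cor}
At rational times, $u(\cdot,t)-e^{i(\partial_{xx}+P)t}g$ is continuous for every $g\in L^2$, and it is Lipschitz if $g$ is of bounded variation.
\end{corollary}

\begin{proof}
The map $R$ commutes with translations, so \eqref{R2} shows that it maps $L^2$ continuously into $C(\T)$. This gives the first claim. If $g$ is of bounded variation, then $v(s)$ is bounded in $L^\infty$ by \eqref{duh}. The translates of $v$ solve the same equation, so \eqref{R1} and Gronwall's inequality give $\|v(s,\cdot+h)-v(s)\|_1\les|h|$. By \eqref{R1} again, $R(v(s))$ is Lipschitz in $x$, uniformly in $s$.
\end{proof}

Thus the flow at rational times preserves $BV$, $C(\T)$ and $L^r$ for $2\leq r\leq\infty$. This is a nonlinear version of an observation of Taylor \cite{mtay}.

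For a finite set $\Sigma\subset\T$, let $Y^k(\Sigma)$ be the space of functions which are in $W^{k,\infty}$ on each arc of $\T\setminus\Sigma$. For $0<\rho\leq1$, let $Y_\rho$ be the space of functions whose restriction to each arc of $\T\setminus\Lambda_Q$ extends to a bounded holomorphic function on the complex $\rho$-neighborhood of that arc, with the supremum norm. We prove the following in Section~\ref{sec:poly}.

\begin{proposition}\label{gain}
i) Let $k\geq1$ and let $\Sigma\subset G$ be finite. Assume that $\kappa$ is piecewise $C^k$ with breaks in a finite subset of $G$. Then there is a finite $\Sigma'\subset G$ such that $R$ maps bounded subsets of $Y^k(\Sigma)$ into bounded subsets of $Y^{k+1}(\Sigma')$.\\
ii) If $q\mid Q$ and $\kappa\in Y_1$, then $X$ is Lipschitz on bounded subsets of $Y_\rho$, uniformly in $0<\rho\leq1$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
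By the proof of Corollary~\ref{cor}, $v(s)$ is bounded in $Y^1(S+\Lambda_q)$ for $s\in[0,1]$. Suppose that it is bounded in $Y^k(\Sigma)$ for a finite $\Sigma\subset G$. By Proposition~\ref{gain} and \eqref{duh}, it is then bounded in $Y^{k+1}((\Sigma'\cup S)+\Lambda_q)$. Part i) follows by induction. Part ii) is the case $G\subset\Lambda_Q$.

For iii), let $K=\sup_s\|v(s)\|_\infty$. By Proposition~\ref{gain}, data of norm at most $K+1$ in $Y_\rho$ give a solution in $Y_\rho$ for a time $s_0>0$ which does not depend on $\rho$. If $v(s)\in Y_\rho$, then its norm in $Y_{\rho'}$ is at most $K+1$ for small $\rho'$. By uniqueness in $L^2$ we get $v(s')\in Y_{\rho'}$ for $s\leq s'\leq s+s_0$. Since $g\in Y_1$, we reach $s=1$ in finitely many steps.
\end{proof}

\section{Proof of Theorem~\ref{ode}}

\subsection*{The monodromy matrix}
For $v\in L^2(\T)$ let $M(x,\la)$ be the transfer matrix from $x$ to $x+2\pi$ of the Zakharov--Shabat system $\Psi_x=U\Psi$. We write
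$$U=\begin{pmatrix}i\la/2&v\\ w&-i\la/2\end{pmatrix},\qquad M=D(\la)I+A,\qquad A=\begin{pmatrix}a&b\\ c&-a\end{pmatrix}.$$
The half trace $D$ does not depend on $x$. We have $A^2=(D^2-1)I$ and $A_x=[U,A]$, that is,
\be\label{abc}
a_x=vc-wb,\qquad b_x=i\la b-2va,\qquad c_x=-i\la c+2wa.
\ee
Also $D(\bar\la)=\overline{D(\la)}$ and $c(x,\la)=-\frac\mu2\overline{b(x,\bar\la)}$.

Expand $M$ in iterated integrals of $v$ and $w$. Each term carries a factor $e^{i\la(\pi-\theta)}$, where $\theta$ is the total length of the subintervals on which the second component propagates. This gives
\be\label{bD}
b(x,\la)=\int_0^{2\pi}e^{i\la(\pi-\theta)}B(v)(x,\theta)\,d\theta,\quad
D(\la)=\cos\pi\la+\int_0^{2\pi}e^{i\la(\pi-\theta)}\mathfrak d(\theta)\,d\theta,
\ee
and similar formulas for $a$ and $c$. The terms of order $m\geq2$ obey the first bound in \eqref{Bm}, so $\mathfrak d\in L^\infty$ depends continuously on $v\in L^2$. By the Riemann--Lebesgue lemma,
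\be\label{RL}
M(x,\la)=\mathrm{diag}(e^{i\pi\la},e^{-i\pi\la})+o(e^{\pi|\Im\la|}),\qquad|\la|\to\infty,
\ee
uniformly in $x$ and in $v$ in compact subsets of $L^2$.

From now on $D$ is the half trace of $g$. Take a large integer $N_0$, which can be chosen locally uniformly in $g$, and let
$$\Omega=\{|\la|>N_0,\ \mathrm{dist}(\la,\Z)>1/5\}.$$
By \eqref{RL} and Rouch\'e's theorem there is a unique holomorphic function $\xi$ on $\Omega$ with
$$\cos\pi\xi(\la)=D(\la),\qquad|\xi(\la)-\la|<1/20.$$
It satisfies $\xi(\bar\la)=\overline{\xi(\la)}$ and $|\sin\pi\xi|\gtrsim e^{\pi|\Im\la|}$, and $\xi-\la\to0$ at infinity.

We use the positively oriented circles $C_N=\{|\la|=N+\frac12\}$ for $N\geq N_0$, and $\Gamma_n=\{|\la-n|=\frac14\}$ for $|n|>N_0$. On $\Gamma_n$ we write
$$\la=n+z,\qquad\xi=n+\zeta_n(z),\qquad\delta_n(z)=(-1)^nD(n+z)-\cos\pi z.$$
Then $\cos\pi\zeta_n=\cos\pi z+\delta_n$. Hence $\zeta_n-z$ is a holomorphic function of the small quantity $\delta_n$, which vanishes when $\delta_n=0$.

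\subsection*{Flows defined by contour integrals}
Let $\Gamma$ be a finite union of these circles with disjoint interiors. Let $\varphi$ be holomorphic near $\Gamma$, with $\varphi(\bar\la)=\overline{\varphi(\la)}$. Define
\be\label{Xphi}
X_\varphi(v)(x)=-\frac1{4\pi}\int_\Gamma\frac{\varphi(\la)}{\sin\pi\xi(\la)}\,b(x,\la)\,d\la.
\ee
Here $b$ is computed from $v$, while $\xi$ is always computed from $g$. If the half trace of $v$ is $D$, we put
$$Z=\frac A{i\sin\pi\xi}=\begin{pmatrix}\alpha&\beta\\ \gamma&-\alpha\end{pmatrix}.$$
In that case $Z^2=I$ and $X_\varphi(v)=\frac1{4\pi i}\int_\Gamma\varphi\beta\,d\la$.

\begin{lemma}\label{lem:flows}
Let $g$ be smooth. The equation $\partial_sv=X_\varphi(v)$, $v(0)=g$, has a global solution. It is smooth, and its $L^2$ norm and half trace are conserved. If $\widetilde\varphi-\varphi$ is a constant in $2\pi\Z$ on each circle of $\Gamma$, then the solutions for $\varphi$ and $\widetilde\varphi$ agree at $s=1$.
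\end{lemma}

\begin{proof}
The field $X_\varphi$ is Lipschitz on bounded subsets of $L^2$. Put $\psi=-\varphi/(2\sin\pi\xi)$. By the symmetry of $\psi$ and the relation between $b$ and $c$,
$$v_s=\frac1{2\pi}\int_\Gamma\psi b\,d\la,\qquad w_s=-\frac1{2\pi}\int_\Gamma\psi c\,d\la.$$
The first equation in \eqref{abc} gives $\partial_s\int_\T vw=0$, so the solution is global. By \eqref{abc}, $X_\varphi$ maps bounded subsets of $H^j$ into bounded subsets of $H^{j+1}$, so the solution is smooth.

For $\la\notin\Gamma$ let
$$V(x,s,\la)=\frac1{2\pi i}\int_\Gamma\frac{\psi(\la')A(x,s,\la')}{\la'-\la}\,d\la'.$$
Since $U(\la')-U(\la)=\frac i2(\la'-\la)\,\mathrm{diag}(1,-1)$, the equation $A_x=[U,A]$ gives $V_x-[U,V]=U_s$. As $V$ is periodic in $x$, it follows that $M_s=[V,M]$. In particular the half trace is conserved.

Fix $x$ and solve $F_s=VF$, $F|_{s=0}=I$. Then $F$ is holomorphic and invertible off $\Gamma$, it tends to $I$ at infinity, and $M(s)=FM(0)F^{-1}$. It has continuous boundary values $F_+$ from inside and $F_-$ from outside. The jump of $V$ is $V_+-V_-=-\frac i2\varphi Z(s)$, and $Z(s)=F_-Z(0)F_-^{-1}$. Therefore
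$$\partial_s(F_-^{-1}F_+)=-\tfrac i2\varphi Z(0)F_-^{-1}F_+,\qquad F_-^{-1}F_+=\exp\big(-\tfrac i2s\varphi Z(0)\big).$$
Since $Z(0)^2=I$, adding $2\pi l$ to $\varphi$ multiplies this matrix at $s=1$ by $(-1)^l$. So at $s=1$ the function $\widetilde FF^{-1}$ becomes entire after a change of sign inside some of the circles. By Liouville's theorem $\widetilde F=F$ outside the circles. Hence $\widetilde M(1)=M(1)$ for all $x$ and $\la$. The second equation in \eqref{abc} now gives $\widetilde v(1)=v(1)$, since $a(x,\cdot)\not\equiv0$ by \eqref{RL}.
\end{proof}

The next lemma is classical. We recall the proof because we need uniformity on $\Omega$.

\begin{lemma}\label{lem:asym}
Let $g$ be smooth, and let $\mathcal I$ be the set of smooth $v$ with half trace $D$. Then $\mathcal I$ is bounded in every $H^j$. As $\la\to\infty$ in $\Omega$ we have $\xi=\la+\frac P{2\la}+O(\la^{-2})$ and, uniformly in $x$ and $v\in\mathcal I$,
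$$\beta=-\frac{2iv}\la-\frac{2v_x}{\la^2}+\frac{2i(v_{xx}+\mu|v|^2v)}{\la^3}+O(\la^{-4}).$$
\end{lemma}

\begin{proof}
First let $v$ range over a subset of $\mathcal I$ which is bounded in every $H^j$. By \eqref{RL}, $Z\to\mathrm{diag}(1,-1)$ uniformly. By \eqref{abc},
$$\beta=-2i(\la+i\partial_x)^{-1}(v\alpha),\qquad\gamma=-2i(\la-i\partial_x)^{-1}(w\alpha),\qquad\alpha_x=v\gamma-w\beta.$$
The two resolvents have norm at most $5$ on each $H^j$, so by induction $Z$ is bounded in each $H^j$. Now use repeatedly
$$(\la\pm i\partial_x)^{-1}=\la^{-1}\mp i\la^{-1}(\la\pm i\partial_x)^{-1}\partial_x,\qquad\alpha=\sqrt{1-\beta\gamma}.$$
This gives complete expansions of $\alpha,\beta,\gamma$ in powers of $1/\la$, with uniform remainders. We find $\gamma=-2iw/\la+\cdots$, $\alpha=1+2vw/\la^2+\cdots$, and the stated terms of $\beta$.

The vector $(1,\frac\gamma{1+\alpha})^T$ is a periodic eigenvector of $M$ with eigenvalue $e^{i\pi\xi}$, so a scalar multiple of it solves $\Psi_x=U\Psi$. The first row of that equation gives
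$$\xi=\la+\frac1{i\pi}\int_\T\frac{v\gamma}{1+\alpha}\,dx,$$
and hence the expansion of $\xi$. Its coefficients are the usual polynomial conserved integrals of the NLS, see \cite{FT,GK}. Up to nonzero factors they include $\int(|\partial_x^jv|^2+\text{lower order terms})$ for every $j$, and they bound all Sobolev norms by the Gagliardo--Nirenberg inequality. They are determined by $D$. Hence $\mathcal I$ itself is bounded in every $H^j$, and the argument applies to all of $\mathcal I$.
\end{proof}

\subsection*{Removing the dispersion}
Let $g$ be smooth, and let $v_N$ be the solution given by Lemma~\ref{lem:flows} for $\Gamma=C_N$ and $\varphi=t\xi^2$. It stays in $\mathcal I$. Since $\xi^2=\la^2+P+O(\la^{-1})$, Lemma~\ref{lem:asym} gives
$$\partial_sv_N=it\big(\partial_{xx}v_N+\mu|v_N|^2v_N-Pv_N\big)+O(1/N).$$
By Gronwall's inequality in $L^2$,
\be\label{vN}
v_N(1)\to e^{-iPt}u(\cdot,t).
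\ee

Deform $C_N$ in \eqref{Xphi} into $C_{N_0}$ and the circles $\Gamma_n$ with $N_0<|n|\leq N$. On $\Gamma_n$ we have $\xi^2=n^2+2n\zeta_n+\zeta_n^2$. The quotient $\zeta/\sin\pi\zeta$ is a holomorphic function of $\cos\pi\zeta\in\C\setminus(-\infty,-1]$, and $\cos\pi\zeta_n=(-1)^nD$ is close to $\cos\pi z$ in the disc $|z|\leq\frac14$. Thus $\zeta_n/\sin\pi\xi$ extends holomorphically inside $\Gamma_n$, and the term $2n\zeta_n$ contributes nothing to \eqref{Xphi}. By Lemma~\ref{lem:flows} we may also replace $tn^2$ by $r(n)$. Therefore $v_N(1)=\widetilde v_N(1)$, where $\widetilde v_N$ is the solution for the field $X_N=X_\varphi$ with
$$\varphi=t\xi^2\ \text{ on }C_{N_0},\qquad\varphi=r(n)+t\zeta_n^2\ \text{ on }\Gamma_n,\quad N_0<|n|\leq N.$$

We now compute $X_N$. The formulas in this paragraph make sense for every $g\in L^2$. Put
$$H_n(\zeta)=\frac{r(n)+t\zeta^2}{\sin\pi\zeta},\qquad E_n(z)=H_n(\zeta_n(z))-H_n(z).$$
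The integral of $H_n(z)e^{iz(\pi-\theta)}$ over $|z|=\frac14$ is $2ir(n)$. Inserting \eqref{bD} in \eqref{Xphi}, we obtain
\be\label{XN}
X_N(v)(x)=\int_0^{2\pi}\Big(-\frac i{2\pi}\sum_{|n|\leq N}r(n)e^{-in\theta}+\kappa_N(\theta)\Big)B(v)(x,\theta)\,d\theta,
\ee
where
\be\label{kappa}
\kappa_N(\theta)=\kappa_*(\theta)-\frac1{4\pi}\int_{|z|=1/4}e^{iz(\pi-\theta)}\sum_{N_0<|n|\leq N}E_n(z)e^{-in\theta}\,dz
\ee
and $\kappa_*$ is the entire function
$$\kappa_*(\theta)=-\frac t{4\pi}\int_{C_{N_0}}\frac{\xi^2e^{i\la(\pi-\theta)}}{\sin\pi\xi}\,d\la+\frac i{2\pi}\sum_{|n|\leq N_0}r(n)e^{-in\theta}.$$
By \eqref{bD}, the $\delta_n(z)$ are the Fourier coefficients of the bounded function $2\pi e^{iz(\pi-\theta)}\mathfrak d(\theta)$. Moreover $E_n$ is a holomorphic function of $\delta_n$, and
$$E_n=e_n(z)\delta_n+O(|\delta_n|^2),$$
with $e_n(z)$ bounded and $q$-periodic in $n$. By Plancherel's theorem $\kappa_N$ converges in $L^2$ to a function $\kappa$, and $\kappa\in L^2$ depends continuously on $g$ for fixed $N_0$. In fact $\kappa\in L^\infty$, because a periodic multiplier acts as a finite combination of translations and the error is absolutely summable.

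Let $g$ be smooth again and $v\in\mathcal I$. By Lemma~\ref{lem:asym}, on $\Gamma_n$ we have
$$(r(n)+t\zeta_n^2)\beta=-2iv\,\frac{r(n)+tz^2}{n+z}+O(n^{-2}).$$
The main term is holomorphic inside $\Gamma_n$. Hence $X_N(v)$ converges, with error $O(1/N)$ uniformly in $x$ and $v\in\mathcal I$.

The limit is $X(v)$. Indeed, for $m\geq3$ the domain of integration in $B_m$ is a product of two simplices of sizes $\theta$ and $2\pi-\theta$. So $B_m$ is continuous in $\theta$ and vanishes at both endpoints, and $B(v)(x,\cdot)$ is a continuous periodic function. The first part of \eqref{XN} is $-i\sum_j\rho_j$ times the $N$th Fourier partial sum of this function at $2\pi j/q$. It converges, and by Fej\'er's theorem its limit is the first term of \eqref{X}.

Thus $\partial_s\widetilde v_N=X(\widetilde v_N)+O(1/N)$ and $\|\widetilde v_N\|_2=\|g\|_2$. By \eqref{R2} and Gronwall's inequality, $\widetilde v_N$ converges in $C([0,1];L^2)$ to a solution $v$ of \eqref{flow} with constant $L^2$ norm. By \eqref{vN}, $u(\cdot,t)=e^{iPt}v(1)$.

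For general $g\in L^2$, take smooth $g_j\to g$ and a common $N_0$. The corresponding functions $\kappa$ converge in $L^2$, so the vector fields converge uniformly on bounded sets. The solutions of \eqref{flow} then converge by Gronwall's inequality, and the NLS solutions converge by wellposedness. This proves the first part of the theorem.

\subsection*{Regularity of $\kappa$}
Let $g$ be piecewise smooth. We may assume that $0\in S$. Consider an arc of length $\ell$ between consecutive points of $S$. By the standard asymptotic diagonalization of $U$, for each $J$ the transfer matrix across this arc is
\be\label{wkb}
e^{i\la\ell/2}T_+(\la)+e^{-i\la\ell/2}T_-(\la)+O(|\la|^{-J-1}),\qquad|\Im\la|\leq1,
\ee
where $T_\pm$ are polynomials in $1/\la$. The product of these matrices involves only the exponentials $e^{i\la(\pi-\omega)}$, where $\omega$ is a sum of some of the lengths. Therefore
$$\delta_n(z)=\sum_{j=1}^Jn^{-j}\sum_\omega c_{j,\omega}(z)e^{-in\omega}+O(|n|^{-J-1}),$$
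uniformly in $|z|=\frac14$, where $\omega$ runs over a finite subset of $G$. There is no term with $j=0$ since $\delta_n\to0$. By Taylor's formula $E_n(z)$ has an expansion of the same form, with a larger finite subset of $G$. The function $\sum_{n\neq0}n^{-j}e^{-in(\omega+\theta)}$ is a polynomial in $\theta$ between the points of $-\omega+2\pi\Z$, and the remainder contributes a $C^{J-1}$ function to \eqref{kappa}. Since $J$ is arbitrary, the claim for piecewise smooth $g$ follows.

Finally, let $g$ be a step function with breaks in $\Lambda_Q$, where $q\mid Q$. The transfer matrix across an arc is
$$\cos(\ell\nu)I+\nu^{-1}\sin(\ell\nu)U,\qquad\nu=\tfrac\la2\big(1+2\mu|g|^2\la^{-2}\big)^{1/2}.$$
So \eqref{wkb} holds without remainder, with $T_\pm$ holomorphic in $1/\la$ near $0$. Hence there is $N_1>N_0$ such that
$$E_n(z)=\sum_{j\geq1}\epsilon_j(n,z)n^{-j}\quad\text{for }|n|\geq N_1,\qquad|\epsilon_j|\les(N_1/2)^j,$$
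where $\epsilon_j$ is $Q$-periodic in $n$. We claim that, off $\Lambda_Q$,
$$\Big|\partial_\theta^l\sum_{|n|\geq N_1}\epsilon_j(n,z)n^{-j}e^{-in\theta}\Big|\les2^{-j}N_1^{l+1},\qquad l\geq0.$$
For $l\leq j-2$, sum the absolute values. For $l=j-1$, use the uniform boundedness of the partial sums of $\sum n^{-1}\sin n\theta$. For $l\geq j$, the differentiated series over all $n\in\Z$ is a distribution supported on $\Lambda_Q$, so it suffices to bound the terms with $|n|<N_1$. Summing in $j$ shows that the pieces of $\kappa$ are entire. This completes the proof of Theorem~\ref{ode}.

\section{Proof of Proposition~\ref{gain}}\label{sec:poly}

We begin with an elementary lemma, of a kind familiar in the theory of splines.

\begin{lemma}\label{lem:push}
Let $\mathcal P$ be a convex polytope of dimension $d\geq1$ all of whose vertices lie in the hyperplanes $x=x_-$ and $x=x_+$, where $x_-<x_+$. Let $\nu$ be a multiple of Lebesgue measure on $\mathcal P$, and let $\Phi$ be continuous on $\mathcal P$. Then the image of $\Phi\nu$ under $x$ has on $(x_-,x_+)$ the density
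\be\label{push}
[\Phi]_\nu(x)=\sum_T\frac{d\,\nu(T)}{x_+-x_-}\binom{d-1}{l_T}\tau^{l_T}(1-\tau)^{d-1-l_T}\,\mathbb E\,\Phi\big((1-\tau)Y_-+\tau Y_+\big).
\ee
Here $\tau=\frac{x-x_-}{x_+-x_-}$, and $T$ runs over the simplices meeting both hyperplanes in a triangulation of $\mathcal P$ without new vertices. The points $Y_\pm$ are independent and uniformly distributed on the faces $T\cap\{x=x_\pm\}$, and $l_T$ is the dimension of $T\cap\{x=x_+\}$.
\end{lemma}

\begin{proof}
The barycentric coordinates of a uniform point of $T$ have the Dirichlet distribution. The sum $\tau$ of those belonging to the vertices with $x=x_+$ has the beta density in \eqref{push}. The two groups of coordinates, once normalized, are uniform and independent of each other and of $\tau$.
\end{proof}

We may assume that $0\in\Sigma$, and we regard $\Sigma$ as a periodic subset of $\R$. Let $\Theta\subset[0,2\pi]$ consist of the breaks of $\kappa$ and the points $2\pi j/q$, $0\leq j\leq q$. Consider the term of degree $m$ in $R$, with arguments $f_1,\dots,f_m$, for $0\leq x\leq2\pi$. Split the range of each $y_i$ at the points of $\Sigma$, and the range of $\theta$ at the points of $\Theta$. The term becomes a sum of at most $C^m$ densities, in the variable $x$, of measures $\Phi\nu$ on polytopes. Each polytope is defined by
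$$0\leq x\leq2\pi,\qquad x\leq y_1\leq\dots\leq y_m\leq x+2\pi,$$
by confining each $y_i$ to an interval between consecutive points of $\Sigma$, and by one of the following two conditions.
\begin{itemize}
\item $\theta$ lies between two consecutive points of $\Theta$. Then $\Phi=\kappa(\theta)\prod f_i(y_i)$, and $\nu$ is Lebesgue measure in the coordinates $(x,\theta,y_2,\dots,y_m)$.
\item $\theta=2\pi j/q$ and $m\geq3$. Then $\Phi=-i\rho_j\prod f_i(y_i)$, and $\nu$ is Lebesgue measure in the coordinates $(x,y_2,\dots,y_m)$.
\end{itemize}
We discard the polytopes of measure zero. In both cases
\be\label{y1}
y_1=x+\theta+y_2-y_3+\dots+y_{m-1}-y_m.
\ee

The next lemma is the key point. It uses the fact that the signs in \eqref{theta} alternate along the ordering of the $y_i$.

\begin{lemma}\label{lem:vertex}
For every $m$, the $x$ coordinates of the vertices of these polytopes lie, modulo $2\pi$, in the finite set
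$$\Sigma'=\Sigma\cup\Big\{\pm\Big(\theta-\sum_{\sigma\in\Sigma/2\pi\Z}\varepsilon_\sigma\sigma\Big):\ \theta\in\Theta,\ \varepsilon_\sigma\in\{0,\pm1\}\Big\}\subset G.$$
\end{lemma}

\begin{proof}
Take a vertex with $x\notin\Sigma$, and group the $y_i$ into maximal blocks of equal values. Call a block free if its value is not in $\Sigma\cup\{x,x+2\pi\}$. Each free block can be moved slightly in both directions. So can $x$, together with the blocks at $x$ and $x+2\pi$. These motions preserve all constraints except possibly the one on $\theta$. Since we are at a vertex, the constraint on $\theta$ is active, and no nontrivial combination of the motions fixes $\theta$. Hence $\theta\in\Theta$, there is no free block, and $\theta$ varies when $x$ is moved.

The signs in a block alternate, so they add up to $0$ or $\pm1$. The signs of $y_1$ and $y_m$ are positive, so the sums $\varepsilon'$ and $\varepsilon''$ for the blocks at $x$ and $x+2\pi$ are $0$ or $1$. By \eqref{theta},
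$$\theta\equiv(\varepsilon'+\varepsilon''-1)x+\sum_\sigma\varepsilon_\sigma\sigma\pmod{2\pi}.$$
The coefficient of $x$ is nonzero, so it equals $\pm1$.
\end{proof}

Fix consecutive points $x_-<x_+$ of $\Sigma'$, and intersect each polytope with the slab $x_-\leq x\leq x_+$. The resulting polytope $\mathcal P$ and all of its facets have their vertices on the boundary of the slab, so Lemma~\ref{lem:push} applies to them. Since the $y_i$ are ordered and lie in $[0,4\pi]$, the volume of $\mathcal P$, and of its projection along any coordinate direction, is at most $C^m/m!$.

In \eqref{push} the arguments $y_i$ and $\theta$ are affine in $\tau$, with slopes at most $2\pi$. Thus, if $\Phi$ is a product of functions $F_i$ of these variables,
\be\label{Cj}
\|[\Phi]_\nu\|_{C^j}\leq C^m\,\nu(\mathcal P)\prod_i\|F_i\|_{C^j}.
\ee
Here $C$ depends on $j$ and $x_+-x_-$, but not on $m$. The same bound holds for the facets.

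\smallskip
\noindent\emph{Proof of i).} By approximation on each arc we may assume that the $f_i$ are piecewise smooth. Normalize $\|f_i\|_{Y^k(\Sigma)}\leq1$. By \eqref{Cj} the derivatives of $[\Phi]_\nu$ of order at most $k$ are bounded by $C^m/m!$. It remains to treat the derivative of order $k+1$.

The derivative of $\chi_{\mathcal P}$ in a coordinate direction is a signed sum of Lebesgue measures on the facets. By convexity their total mass is twice the volume of the projection of $\mathcal P$ in that direction. Denote these measures by $\nu'$ for the direction $x$, and by $\nu''$ for the direction $y_2$. For $C^1$ functions $\Psi$ on $\mathcal P$ we then have, on $(x_-,x_+)$,
$$\frac d{dx}[\Psi]_\nu=[\partial_x\Psi]_\nu+\sum\pm[\Psi]_{\nu'},\qquad[\partial_{y_2}\Psi]_\nu=\sum\pm[\Psi]_{\nu''}.$$
Iterating the first identity gives
$$\Big(\frac d{dx}\Big)^{k+1}[\Phi]_\nu=[\partial_x^{k+1}\Phi]_\nu+\sum_{j=0}^k\sum\pm\Big(\frac d{dx}\Big)^{k-j}[\partial_x^j\Phi]_{\nu'}.$$
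By \eqref{y1}, $\partial_x$ acts only on $f_1$. So each term of the double sum involves at most $k$ derivatives of each factor, and the sum is bounded by $C^m/m!$ by \eqref{Cj}. For the first term, when $m\geq3$, write
$$f_1^{(k+1)}(y_1)f_2(y_2)=\partial_{y_2}\big(f_1^{(k)}(y_1)f_2(y_2)\big)-f_1^{(k)}(y_1)f_2'(y_2).$$
The other factors do not depend on $y_2$. The second identity and \eqref{Cj} with $j=0$ give the bound $C^m/m!$, since $k\geq1$. When $m=1$ we use the direction $\theta$ in place of $y_2$, and the derivative falls on $\kappa$.

Hence the term of degree $m$ has norm at most $\frac{C^m}{m!}\|v\|_{Y^k(\Sigma)}^m$ in $Y^{k+1}(\Sigma')$. Summing in $m$ proves i).

\smallskip
\noindent\emph{Proof of ii).} Take $\Sigma=\Lambda_Q$ and $\Theta=\Lambda_Q\cap[0,2\pi]$. Then $\Sigma'=\Lambda_Q$ and $x_+-x_-=2\pi/Q$. On $\mathcal P$ each of the variables $y_i$ and $\theta$ stays in a single interval of this same length. In \eqref{push} it is therefore an affine function of $x$ which maps $[x_-,x_+]$ into that interval, with slope at most $1$ in absolute value. Such a function maps the complex $\rho$-neighborhood of $[x_-,x_+]$ into the $\rho$-neighborhood of that interval. The polynomials in \eqref{push} are bounded by $C^m$ there. So the $m$-linear term has norm at most $C^m/m!$ on $Y_\rho$, uniformly in $\rho\leq1$. The operator $L$ and the conjugation $v(x)\mapsto\overline{v(\bar x)}$ are also uniformly bounded on $Y_\rho$. This proves ii).\qed

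\section{Proof of Theorem~\ref{converse}}\label{sec:conv}

After multiplying $u$ by a phase we may assume that $f(0)=0$. Write
$$f(\rho)=\mu\rho+c\rho^m+O(\rho^{m+1}),\qquad m\geq2,\quad c\neq0,$$
where $\mu$ may be zero. In \cite{bourgain}, Bourgain solved NLS with any odd power by a contraction argument in $X^{s,b}$ spaces, for all $s$ above a threshold which is less than $\frac12$. Step functions belong to $H^s$ for all $s<\frac12$. So for $g$ in a small ball of $V_Q$ the solution exists up to time $t$, and it is the sum of a convergent series of homogeneous polynomials in $(g,\bar g)$.

For real $\varepsilon$, let $h(\varepsilon)$ be the difference at time $t$ between the solution with data $\varepsilon g$ and the solution of the equation with nonlinearity $\mu|u|^2u$ and the same data. If the ball is small enough, $h$ extends to a bounded holomorphic $L^2$-valued function on $|\varepsilon|<2$. Its first term is $\varepsilon^{2m+1}\mathcal W(g)$, where
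$$\mathcal W(g)=ic\int_0^te^{i(t-\tau)\partial_{xx}}\big(|e^{i\tau\partial_{xx}}g|^{2m}e^{i\tau\partial_{xx}}g\big)\,d\tau.$$
For $t\in2\pi\Z$ only the resonant interactions contribute to this integral. That such terms obstruct integrability goes back to Zakharov and Schulman \cite{ZS}. We need to know that they are singular everywhere.

\begin{lemma}\label{lem:rough}
For each open interval $I$ there is a $g\in V_Q$ such that $\mathcal W(g)\notin C^2(I)$.
\end{lemma}

\begin{proof}
We write $\widehat F(n)=\frac1{2\pi}\int_\T Fe^{-inx}dx$. Let $g_0=\sum_{Q\nmid n}n^{-1}e^{inx}$. This is a difference of two sawtooth functions with the same slope, and it belongs to $V_Q$. The function $\mathcal W(\alpha+\beta g_0)$ is a polynomial in $\alpha,\bar\alpha,\beta,\bar\beta$. The coefficient of $\alpha^{m-2}\bar\alpha^m\beta^3$ is a nonzero multiple of
$$W=-\frac1t\int_0^te^{i(t-\tau)\partial_{xx}}\big(e^{i\tau\partial_{xx}}g_0\big)^3d\tau,$$
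so it suffices to show that $W\notin C^2(I)$. We have
$$\widehat W(n)=-\sum\frac1{n_1n_2n_3},$$
where the sum is over the $n_i$ not divisible by $Q$ with $\sum n_i=n$ and $\sum n_i^2=n^2$.

Given the first equation, the second is equivalent to $\sum1/n_i=0$. For $n>0$ exactly one $n_i$ is negative, and up to the position of that entry the solutions are
$$\big(-dab,\ da(a+b),\ db(a+b)\big),\qquad n=d(a^2+ab+b^2),$$
with positive integers $a,b,d$ and $\gcd(a,b)=1$. Each admissible solution contributes the positive number $d^{-3}(ab(a+b))^{-2}$. If $a\leq b$, then $a^2+ab+b^2\leq3b(a+b)$. Therefore
\be\label{Wn}
0\leq n^2\widehat W(n)\les\sum_{\substack{d(a^2+ab+b^2)=n\\ a\leq b}}\frac1{da^2},\qquad n>0.
\ee
Let $n_\ell=\ell^2+\ell+1$ with $\ell\equiv1\pmod Q$. The solution with $(a,b,d)=(1,\ell,1)$ is congruent to $(-1,2,2)$ modulo $Q$, so it is admissible since $Q\geq3$. Hence $n_\ell^2\widehat W(n_\ell)\geq1$.

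For $|j|\leq K$, let $p_K(j)$ be the average of $n_\ell^2\widehat W(n_\ell+j)$ over these $\ell$ in $[K,2K]$. The equation $n_\ell+j=d(a^2+ab+b^2)$ can be written as
$$(2\ell+1)^2-d(2b+a)^2=3da^2-3-4j.$$
If the right side is nonzero, then for fixed $d,a,j$ there are $O(K^\epsilon)$ solutions $(\ell,b)$. Indeed, for nonzero integers $d$ and $e$, the equation $x^2-dy^2=e$ has $O((|de|H)^\epsilon)$ solutions with $1\leq x,y\leq H$, see \cite[Lemma 3.5]{VW}. If the right side is zero, then $j\geq0$ and $da^2=1+\frac{4j}3$. This leaves $O((1+j)^{1/4})$ pairs $(d,a)$, and for each pair $\ell$ determines $b$. Since $d,a\les K^2$, \eqref{Wn} gives
$$p_K(0)\geq1,\qquad0\leq p_K(j)\les\chi_{\{j\geq0\}}(1+|j|)^{-3/4}+K^{-1/2}.$$
Along a subsequence, $p_K(j)\to p(j)$ for every $j$. The function $F=\sum_jp(j)e^{ijx}$ is a nonzero element of the Hardy space $H^2$ of the disc.

Suppose that $W\in C^2(I)$, and let $0\not\equiv\phi\in C_c^\infty(I)$. Then $\widehat{\phi W}(n)=o(n^{-2})$, so for each fixed $l$
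$$\sum_j\widehat\phi(l-j)\,n_\ell^2\,\widehat W(n_\ell+j)\to0,\qquad\ell\to\infty.$$
Average this over $\ell$. The terms with $|j|>K$ are negligible because $\widehat\phi$ decays rapidly. By dominated convergence, $\sum_j\widehat\phi(l-j)p(j)=0$ for all $l$, that is, $\phi F=0$. This is impossible, since a nonzero function in the Hardy space cannot vanish on an interval.
\end{proof}

Consider the countably many open intervals $I$ with rational endpoints which do not meet $\Lambda_Q$. For each of them, $\mathcal W$ induces a polynomial map from $V_Q$ to the vector space $L^2(I)/(L^2(I)\cap C^2(I))$. This map is nonzero by Lemma~\ref{lem:rough}, so its zero set has measure zero. Fix $g$ in our small ball, outside all of these null sets.

Suppose that, for a set of $\varepsilon\in(0,1)$ of positive measure, the solution with data $\varepsilon g$ is smooth on $I$ at time $t$. For these $\varepsilon$ the function $h(\varepsilon)$ is smooth on $I$, by Theorem~\ref{main} (or by the linear theory if $\mu=0$). Let $\phi\in C_c^\infty(I)$ and $h_n(\varepsilon)=\widehat{\phi h(\varepsilon)}(n)$. For each $J$, remove a set of $\varepsilon$ of sufficiently small measure on which $\sup_n(1+|n|)^J|h_n|$ is large. We obtain a compact set $E\subset(0,1)$ of positive measure such that
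$$\sup_E|h_n|\leq C_J(1+|n|)^{-J}\qquad\text{for all }n\text{ and }J.$$
The functions $h_n$ are holomorphic and uniformly bounded on $|\varepsilon|<2$. The harmonic measure of $E$, relative to this disc with $E$ removed, is bounded below by some $\eta>0$ on the circle $|\varepsilon|=\frac32$. By the two constants theorem, $|h_n|\les_J(1+|n|)^{-\eta J}$ on that circle. Cauchy's formula for the coefficient of $\varepsilon^{2m+1}$ shows that $\phi\,\mathcal W(g)$ is smooth. Since $\phi$ is arbitrary, this contradicts the choice of $g$.

Hence on almost every ray from the origin, the data whose solution at time $t$ is smooth on some interval form a null set. These data form a Borel subset of the ball, and Fubini's theorem completes the proof.\qed

\vskip 0.1in
\noindent
{\bf Remark 1.} The two theorems characterize the cubic equation at each single rational time. Let $t=2\pi p/q\neq0$, $q\mid Q$ and $Q\geq3$, and fix $s<\frac12$ in Bourgain's range. Suppose that the time $t$ map of \eqref{nls} preserves piecewise smoothness with breaks in $\Lambda_Q$, for data which are small in $H^s$. Applying it $q$ times gives the same property at time $2\pi p$, so $\deg f\leq1$ by Theorem~\ref{converse}. Conversely, if $\deg f\leq1$ the property holds for data of any size.

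\vskip 0.1in
\noindent
{\bf Remark 2.} Theorem~\ref{converse} is consistent with the simulations in \cite{chenolv,chenolv1}, which concern the leading singularities. It is a statement about almost all small data, and it does not decide the case of a given step function. In part i) of Theorem~\ref{main} the finite set is allowed to grow with $k$ when $G$ is infinite. We have not determined the smallest such set.

\begin{thebibliography}{99}
\bibitem{BV} V. Banica, L. Vega, \emph{Evolution of polygonal lines by the binormal flow}, arXiv:1807.06948.
\bibitem{berklei} M. V. Berry, S. Klein, \emph{Integer, fractional and fractal Talbot effects}, J. Mod. Optics 43 (1996).
\bibitem{BP} L. Boulton, B. Pelloni, \emph{The Benjamin--Ono equation and its revival/fractality dichotomy}, arXiv:2612.15041.
\bibitem{bourgain} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I}, Geom. Funct. Anal. 3 (1993).
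\bibitem{chenolv} G. Chen, P. J. Olver, \emph{Dispersion of discontinuous periodic waves}, Proc. Roy. Soc. A 469, 20120407.
\bibitem{chenolv1} G. Chen, P. J. Olver, \emph{Numerical simulation of nonlinear dispersive quantization}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{Chen} X. Chen, \emph{Talbot effect for the periodic Benjamin--Ono equation}, arXiv:2608.02567.
\bibitem{CET} V. Chousionis, M. B. Erdo\u gan, N. Tzirakis, \emph{Fractal solutions of linear and nonlinear dispersive partial differential equations}, Proc. London Math. Soc. 110 (2015).
\bibitem{ET} M. B. Erdo\u gan, N. Tzirakis, \emph{Talbot effect for the cubic non-linear Schr\"odinger equation on the torus}, Math. Res. Lett. 20 (2013).
\bibitem{FT} L. D. Faddeev, L. A. Takhtajan, \emph{Hamiltonian methods in the theory of solitons}, Springer, 1987.
\bibitem{GK} B. Gr\'ebert, T. Kappeler, \emph{The defocusing NLS equation and its normal form}, EMS, 2014.
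\bibitem{HV} F. de la Hoz, L. Vega, \emph{Vortex filament equation for a regular polygon}, Nonlinearity 27 (2014).
\bibitem{KMMT} T. Kappeler, A. Maspero, J.-C. Molnar, P. Topalov, \emph{On the convexity of the KdV Hamiltonian}, arXiv:1502.05857.
\bibitem{KST} T. Kappeler, B. Schaad, P. Topalov, \emph{Scattering-like phenomena of the periodic defocusing NLS equation}, arXiv:1505.07394.
\bibitem{KT} T. Kappeler, P. Topalov, \emph{Arnold--Liouville theorem for integrable PDEs: a case study of the focusing NLS equation}, arXiv:2002.11638.
\bibitem{KV} R. Killip, M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).
\bibitem{Kor} E. Korotyaev, \emph{Hamiltonian and small action variables for periodic dNLS}, arXiv:0911.5235.
\bibitem{McC} R. McConnell, \emph{Non-linear smoothing for the periodic generalized non-linear Schr\"odinger equation}, arXiv:2203.00098.
\bibitem{olv} P. J. Olver, \emph{Dispersive quantization}, Amer. Math. Monthly 117 (2010).
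\bibitem{osk} K. I. Oskolkov, \emph{A class of I. M. Vinogradov's series and its applications in harmonic analysis}, in Progress in approximation theory, Springer, 1992.
\bibitem{rod} I. Rodnianski, \emph{Fractal solutions of the Schr\"odinger equation}, Contemp. Math. 255 (2000).
\bibitem{talbot} H. F. Talbot, \emph{Facts relating to optical science, No. IV}, Philos. Mag. 9 (1836).
\bibitem{mtay} M. Taylor, \emph{The Schr\"odinger equation on spheres}, Pacific J. Math. 209 (2003).
\bibitem{VW} R. C. Vaughan, T. D. Wooley, \emph{Further improvements in Waring's problem}, Acta Math. 174 (1995).
\bibitem{ZS} V. E. Zakharov, E. I. Schulman, \emph{Degenerative dispersion laws, motion invariants and kinetic equations}, Physica D 1 (1980).
\end{thebibliography}

\end{document}
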